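\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cc}{\mathbf c}
\newcommand{\ol}{\overline}
\newcommand{\lmd}{\lambda}
\newcommand{\Lmd}{\Lambda}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Twistor spaces with a cyclic pencil]{Twistor spaces with a cyclic pencil:\\ defining equations and their converse}
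\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the twistor spaces on $n\CP^2$ which have a real pencil of half-anticanonical divisors whose base curve is a cycle of at least four rational curves. They are not assumed to be Moishezon. Each is described by a solution of a linear boundary value problem on the half-plane, with monodromy in a Coxeter group, and a solution comes from a twistor space exactly when it satisfies a positivity condition and its blown-up points do not coincide identically. Positivity is automatic in the Moishezon case. For Honda's double solid twistor spaces we obtain the branch quartic in closed form in $n+3$ parameters, and prove that all parameter values occur apart from an explicit subset of codimension three.
\end{abstract}
\maketitle

\section{Introduction}

Since Hitchin's work \cite{Hi}, the half-anticanonical system $|F|$ has been the main tool for studying compact twistor spaces. With it Poon \cite{Po} and Kreussler--Kurke \cite{KK} showed that the generic twistor space of positive type on $3\CP^2$ is a quartic double solid. On $n\CP^2$ with larger $n$, the Moishezon examples of LeBrun \cite{LB1} and Campana--Kreussler \cite{CK} have $\dim|F|\ge2$. For the toric examples of Joyce \cite{J,F2} the system is usually a pencil, whose base curve is a cycle of rational curves.

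In \cite{H1,H2} Honda found twistor spaces on $n\CP^2$ for which $|(n-2)F|$ gives a double covering of a scroll of planes. The main theorem of \cite{H2} says that the branch divisor is cut out by a quartic
\begin{equation}\label{honda}
z_0z_{n-1}z_n\,f(z_0,\dots,z_{n-2})=Q(z_0,\dots,z_n)^2 ,
\end{equation}
with $f$ linear and $Q$ quadratic. He later proved \cite{H3} that every Moishezon twistor space with $n\ge4$ and $\dim|F|=1$ is either one of the generalized LeBrun spaces of \cite{H4} or a double covering of a scroll branched along a quartic $h_1h_2h_3h_4=Q^2$. These are necessary conditions, and they are far from sufficient: on the scroll, $Q$ in \eqref{honda} has $4n-2$ coefficients, while the moduli space has dimension $n+3$. Existence is obtained there by small deformations. Global converse results, such as \cite{H0} on $3\CP^2$, have relied on a symmetry.

The purpose of this paper is to give a necessary and sufficient description, and to do so without the Moishezon hypothesis. We treat every twistor space on $n\CP^2$ with a real pencil in $|F|$ whose base curve is a cycle of $2k\ge4$ rational curves. A general member $S_\lmd$ of the pencil is a toric surface blown up at points on its boundary, and the defining equations of these points are
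\[
z=\psi(e)\exp(\pi\,\theta(\lmd)\cdot e).
\]
Here $e$ is the exceptional class, $\psi$ is a constant unitary character, and $\theta$ solves a linear boundary value problem on the upper half-plane. Our main result (Theorem \ref{main}) is that twistor spaces correspond bijectively to the pairs $(\theta,\psi)$ for which $\im\theta$ lies in the positive cone of the intersection form and no two of the points coincide identically. For all Moishezon types the positivity is automatic (Corollary \ref{finite}), and in general it is not (Remark \ref{fail}). For the spaces of \cite{H2} the result lists exactly the quartics which occur (Theorem \ref{quartic}). Pencils whose base curve is elliptic, or a cycle of two curves, are not treated. They do not occur on the Moishezon spaces of \cite{H3}.

In Section \ref{s:pencil} we attach $(\theta,\psi)$ to a twistor space. The positivity comes from a closed 2-form on the base 4-manifold. We use the period theory of Looijenga \cite{Lo} and Gross--Hacking--Keel \cite{GHK}, and a theorem of Igusa--Schiffler \cite{IS} on Coxeter elements. Section \ref{s:linear} studies the boundary value problem, which is formally similar to the equations with Weyl group monodromy in \cite{NP}. In Section \ref{s:limit} we show that the property of coming from a twistor space is open and closed. Closedness is proved by estimating the scalar-flat K\"ahler metric attached to a real member \cite{Pon}, using a differential identity of Chen--Cheng \cite{CC}. Section \ref{s:eq} contains the main theorem, the quartic, and the moduli space.

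\medskip\noindent{\bf Notation.}
We write $M=n\CP^2$, $\varpi:Z\to M$ for the twistor fibration, $\sigma$ for the real structure, and $F=K_Z^{-1/2}$. Twistor lines are the fibers of $\varpi$. The upper half-plane is denoted by $\HH$. Its closure is taken in $\CP^1$, and near $\infty$ we tacitly use another real coordinate. Curves and their strict transforms have the same name.

\section{Analysis of the pencil}\label{s:pencil}

\subsection{Rational surfaces and their periods}

A \emph{type} consists of a complete non-singular fan with rays $v_1,\dots,v_{2k}$ in cyclic order, where $k\ge2$ and $v_{i+k}=-v_i$, together with a map $j:\{1,\dots,N\}\to\{1,\dots,k\}$. Put $n=k+N-2$. Let $C=C_1+\dots+C_{2k}$ be the boundary of the toric surface, and write $\ol C_i=C_{i+k}$. A \emph{standard surface} is obtained by blowing up, for each $a$, one smooth point of $C$ on $C_{j(a)}$ and one on $\ol C_{j(a)}$. Repeated points are blown up successively on the strict transform of $C$.

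Let $\Lmd$ be its second cohomology group, $e_a,\ol e_a$ the exceptional classes, and $\PP\subset\Lmd_\RR$ the component of $\{x^2>0\}$ containing the ample classes. The bar extends to an involution of $\Lmd$, with invariant part $\Lmd^+$. For $j$ modulo $k$, let $f_j$ be the class of the toric ruling which has $C_j$ and $\ol C_j$ as sections. The pair $(f_j,f_{j+1})$ defines a birational morphism to $\CP^1\times\CP^1$. So these two classes and $n$ conjugate pairs of exceptional classes form a basis of $\Lmd$. Put
\[
r_a=f_{j(a)}-e_a-\ol e_a,\qquad s_a(x)=x+(x\cdot r_a)r_a,\qquad w_j=\prod_{j(a)=j}s_a .
\]
We have $r_a^2=-2$, $r_a\cdot e_b=\delta_{ab}$, and $r_a\cdot r_b=|\det(v_{j(a)},v_{j(b)})|$ for $a\ne b$. Thus the $s_a$ generate a Coxeter group $W$, and $w_1\cdots w_k$ is a Coxeter element. We use the following theorem \cite[Theorem 1.4]{IS}.

\begin{itemize}
\item[(H)] The braid group acts transitively on the factorizations of a Coxeter element into $N$ reflections.
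\end{itemize}
In particular the reflections in such a factorization generate $W$, and their roots are linearly independent.

We regard $C$ as a fixed curve, with a coordinate $z$ on each $C_i$ which is $0$ on $C_{i-1}$ and $\infty$ on $C_{i+1}$. A \emph{marked surface} is a smooth surface containing $C$ as an anticanonical curve, with an identification $H^2=\Lmd$ obtained by deformation from a standard surface. Its \emph{period} $\vp\in T:=\Hom(\Lmd,\CC^*)$ is defined by $\vp(D)=\prod_{p\in D\cap C}z(p)$, with multiplicities, for divisors $D$ avoiding the nodes. An \emph{internal curve} is a $(-2)$-curve disjoint from $C$. A \emph{root} is the class of an internal curve on some marked surface. We need two known results.

\begin{itemize}
\item[(T1)] (\cite[Theorem 1.8 and \S\S2--3]{GHK}.) Every point of $T$ is the period of a standard surface. Reflections in roots take markings to markings. On a marked surface the internal curves form a base of the system of roots $\delta$ with $\vp(\delta)=1$. Two marked surfaces with the same period and the same base are related by a unique isomorphism which is the identity on $C$ and $\Lmd$.
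\item[(T2)] (\cite[II.2]{Lo}, \cite{BW}.) Let $S_*$ be obtained from a marked surface $\tilde S_*$ by contracting internal curves to rational double points, with Weyl group $W_*$. As a surface containing $C$, $S_*$ has a deformation which is universal at each point of its base. The period identifies the base with an open subset of $T/W_*$, and the pull-back to $T$ is simultaneously resolved by the universal deformation of $\tilde S_*$. Deformations of partial resolutions of $S_*$ blow down to deformations of $S_*$.
\end{itemize}

\begin{lemma}\label{roots}
{\rm(i)} Every root in $\Lmd^+$ is $W$-conjugate to some $r_a$.

{\rm(ii)} A root orthogonal to $f_j$ and $f_{j+1}$ is $e_a-e_b$ or $\ol e_a-\ol e_b$, with $j(a)=j(b)$.
\end{lemma}

\begin{proof}
(i) For such a root, $\delta-\sum(\delta\cdot e_a)r_a$ is orthogonal to all $e_a$, $\ol e_a$ and $C_i$, so it vanishes. Choose a standard surface with distinct blown-up points and $\vp(\delta)=1$. By (T1), $\pm\delta$ is a sum of internal curves, so the coefficients $\delta\cdot e_a$ all have the same sign. Suppose they are non-negative. As $\delta^2<0$, we have $\delta\cdot r_a<0$ for some $a$. Then $s_a\delta$ is a root in which only the $a$-th coefficient has changed, and it has decreased. Unless $\delta=r_a$, the coefficients are still non-negative, and we conclude by induction.

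(ii) The root is a difference of two of the $2n$ exceptional classes, and these have the same intersection numbers with all $C_i$. The exceptional class of a blown-up node is the only one which is negative on its own component of $C$.
\end{proof}

\subsection{Members of the pencil}

A real pencil $\{S_\lmd\}\subset|F|$ is \emph{cyclic} if it has a smooth real member and its base scheme is a cycle $C$ of $2k\ge4$ smooth rational curves with $\sigma(C_i)=C_{i+k}$. We fix one, with a real coordinate $\lmd$, and choose the coordinates on $C$ so that $z\circ\sigma=\bar z$. Let $\hat Z\subset Z\times\CP^1$ be the total space of the pencil, and $E=C\times\CP^1\subset\hat Z$.

Recall that a real irreducible member of $|F|$ is a smooth rational surface with $K^2=8-2n$ \cite{PP}. The twistor lines in it are the real fibers of a ruling; in particular no real fiber is singular. A connected real reducible member consists of two conjugate blowups of $\CP^2$, which meet transversally along a twistor line, and this is the pull-back of a line missing the centers \cite{Po,LB2}. The next lemma is essentially due to Kreussler \cite{Kr}.

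\begin{lemma}\label{members}
There are exactly $k$ reducible members $S_{\lmd_j}=S_j^++S_j^-$. Here $\lmd_j$ is real, $L_j=S_j^+\cap S_j^-$ is the twistor line through $C_j\cap C_{j+1}$, and $S_j^+$ contains $C_{j+1},\dots,C_{j+k}$. All other members are smooth along $C$. After replacing $\lmd$ by $-\lmd$ if necessary, the $\lmd_j$ are in increasing cyclic order, and the twistor lines through smooth points of $C$ on $C_j$ are those contained in the members over the arc $I_j=(\lmd_{j-1},\lmd_j)$.
\end{lemma}

\begin{proof}
The twistor line $L_c$ through $c\in C$ contains two base points, and $F\cdot L_c=2$. So it lies in a unique member $S_{\lmd(c)}$, which is real. No member is singular at a smooth point of $C$, and exactly one is singular at a given node $c$. That member contains $L_c$ for reasons of degree, so it is real, hence reducible. Conversely, since $C$ is connected, a reducible member is singular at a point of $C$. This gives the $\lmd_j$. They are distinct, and $S_{\lmd_j}$ contains no twistor line other than $L_j$. Therefore the continuous function $\lmd(c)$ maps the interior of $C_j$ onto an arc joining $\lmd_{j-1}$ to $\lmd_j$ and containing no $\lmd_i$. Different $j$ give different arcs, because the twistor lines in a smooth member are homologous.
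\end{proof}

\begin{lemma}\label{corner}
Put $t=\lmd-\lmd_j$. Near $t=0$, $\hat Z$ is obtained from the family of quadrics $x_0x_3=tx_1x_2$ by blowing up $2n$ sections, in conjugate pairs, on the base quadrilateral and away from $L_j$. Thus the nearby members are standard surfaces, and
\[
\vp^0(x):=t^{-x\cdot(f_j-f_{j+1})}\vp_\lmd(x)
\]
extends holomorphically to a map into $T$. Every germ $\vp^0$ comes from a family of this form, which is unique up to the order of the blowups.
\end{lemma}

\begin{proof}
The $(-1)$-curves successively contracted by $S_j^\pm\to\CP^2$ lie where $\hat Z\to\CP^1$ is a submersion. So they deform, and can be contracted in the family. Each is a component of the cycle or meets it transversally at one point. The central fiber becomes a union of two planes, so the new family is a family of quadrics. They contain a skew quadrilateral, the image of $C$, which we take to be $x_0x_3=x_1x_2=0$. Since $\hat Z$ is smooth at a general point of $L_j$, the equation can be normalized as stated.

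Up to units, the coordinates on $C_j,C_{j+1},\ol C_j,\ol C_{j+1}$ are $x_1/x_0$, $x_3/x_1$, $x_2/x_3$, $x_0/x_2$. The line $\{x_0=sx_1,\ tx_2=sx_3\}$ of class $f_j$ has period $1/t$, and similarly $f_{j+1}$ has period $t$. The exceptional classes have periods which are units. Finally, such a family is specified by the sections and by the identification of its boundary with $C$, modulo the torus acting on the quadrics. As for a single standard surface \cite[Proposition 2.9]{GHK}, these correspond bijectively to the period, the only change being the power of $t$.
\end{proof}

We call the resulting marking of the nearby members the \emph{marking at $\lmd_j$}. Twistor lines close to $L_j$ miss the exceptional curves. So those in the members over $I_j$ and $I_{j+1}$ have the classes $f_j$ and $f_{j+1}$ respectively.

\subsection{A closed 2-form}

Let $\Omega_\lmd$ be the generator of the dualizing sheaf of $S_\lmd$ which has simple poles along $C$ and residue $\pm dz/z$. The sign is fixed below.

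\begin{lemma}\label{beta}
There is a closed real 2-form $\beta$ on $M\setminus\varpi(C)$ with the following properties, where we also write $\beta$ for $\varpi^*\beta$.

{\rm(i)} For real $\lmd$, $\beta=\re\Omega_\lmd$ on $S_\lmd$ away from $C$ and the twistor lines in $S_\lmd$.

{\rm(ii)} On all holomorphic curves in $S_\lmd\setminus C$, $\lmd\in\HH$, the form $\beta$ has one and the same strict sign at general points.

{\rm(iii)} For a suitable sign of $\Omega$, every 3-chain $G$ in $\hat Z$ over $\HH$ which meets $E$ transversally, away from the nodes, satisfies
\begin{equation}\label{stokes}
\int_{\partial G}\beta=2\pi\int_{G\cap E}d\arg z .
\end{equation}
The same formula holds for $\re\Omega_\lmd$ and chains in $S_\lmd$.
\end{lemma}

\begin{proof}
For $m\notin\varpi(C)$, the function $\lmd$ has degree two on the twistor line $L_m$. At an unramified point $p$, $d\varpi$ identifies $T_pS_\lmd$ with $T_mM$, so $\Omega_\lmd$ gives a complex 2-form $\Omega(p)$ on $T_mM$. It has type $(2,0)$ for the complex structure $J_p$. Vectors in $T_mM$ define holomorphic sections of the normal bundle of $L_m$, and $d\lmd\wedge\Omega_\lmd$ is a 3-form on $Z$. Hence $\Omega(p)$ is meromorphic in $p$, with at most simple poles at the ramification points. Its trace to the $\lmd$-line has no poles, so it is constant. Let $\beta_m$ be half of this trace. For real $\lmd$ the two points are $p$ and $\sigma(p)$, and $\Omega(\sigma p)=\ol{\Omega(p)}$. This proves (i) and closedness.

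Regard $L_m$ as the sphere of K\"ahler forms. By (i), $\beta_m$ is a non-zero vector in their span, orthogonal to each $p$ with $\lmd(p)$ real. These $p$ form a closed curve, so they fill the great circle $\beta_m^\perp$. Thus $\langle\beta,p\rangle$ has constant sign on the connected part of $Z\setminus C$ over $\HH$. On a $J_p$-complex line, $\beta_m$ is a positive multiple of $\langle\beta,p\rangle$ times the area form. This gives (ii).

Near $c\in C$, choose a real $\lmd'\ne\lmd(c)$ and project onto $S_{\lmd'}$ along twistor lines. Then $\beta$ is the pull-back of $\re\Omega_{\lmd'}$. On each $S_\lmd$ with $\lmd\neq\lmd(c)$ the projection is a local diffeomorphism, which preserves orientation and is the identity on $C$. So the integrals converge, and (iii) is the residue formula for $\Omega_{\lmd'}$.
\end{proof}

\begin{lemma}\label{rdp}
A non-real member is a rational surface with at most rational double points.
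\end{lemma}

\begin{proof}
On the minimal resolution $\tilde S$ of the normalization we have $-K=C+D$, where $D\ge0$ is disjoint from $C$. Moreover $D=0$ only if the member is normal with rational double points. Suppose $D\neq0$. Then $H^2(\OO(-C))=H^0(\OO(-D))^*=0$, so $H^1(\OO_{\tilde S})\to H^1(\OO_C)=\CC$ is onto. On any compact surface $H^1(\tilde S,\CC)\to H^1(\OO_{\tilde S})$ is onto. So some class in $H^1(\tilde S,\CC)$ is non-zero on the loop of $C$. By Poincar\'e duality, the tube over a circle $|z|=1$ is then a torsion class in $\tilde S\setminus C$. But $\beta$ is smooth and closed there, and has integral $\pm4\pi^2$ over the tube by \eqref{stokes}. Hence $D=0$. Now $\chi(\OO)=1$ and $-K=C$, so $\tilde S$ is rational by Castelnuovo's criterion.
\end{proof}

For $\lmd\in\HH$ we define a real cohomology class $\kappa_\lmd$ on the minimal resolution of $S_\lmd$ by
\[
\kappa_\lmd\cdot[\Gamma]=\frac1{2\pi^2}\int_\Gamma(\beta-\re\Omega_\lmd),
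\]
for 2-cycles $\Gamma$ transverse to $C$. By Lemma \ref{beta} (iii) this is well defined. Applying \eqref{stokes} to families of very ample curves gives
\begin{equation}\label{dk}
\pi\,d(\kappa\cdot x)=d\arg\vp(x).
\end{equation}
So $\kappa$ is harmonic. By simultaneous resolution it is bounded near singular members.

\begin{proposition}\label{kappa}
The section $\kappa$ is bounded, has boundary value $f_j$ on $I_j$, and takes values in $\ol\PP$. It is positive on each internal curve which is not contracted in $S_\lmd$, and zero on those which are.
\end{proposition}

\begin{proof}
For $\lmd\in I_j$, the twistor lines divide $S_\lmd$ into two halves. Cycles in the two halves span $f_j^\perp$. By Lemma \ref{beta} (i), $\kappa$ tends to zero on them as we approach $\lmd$. So the boundary value is $m_jf_j$, and $m_j$ is constant by \eqref{dk}, because $\vp(x+\ol x)$ is real on $I_j$. By Lemma \ref{corner} and \eqref{dk}, $\kappa$ is bounded near $\lmd_j$ and $m_jf_j-m_{j+1}f_{j+1}=f_j-f_{j+1}$. Thus $m_j=1$.

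The form $\Omega_\lmd$ vanishes on holomorphic curves. So by Lemma \ref{beta} (ii), $\kappa$ has a fixed sign on uncontracted curves transverse to $C$. An ample class near the boundary shows that the sign is positive. In particular $\kappa$ is pseudo-effective. By adjunction a negative curve is internal, or a $(-1)$-curve transverse to $C$, or some $C_i$. Finally $\kappa\cdot C_i$ is a single-valued bounded harmonic function with non-negative boundary values. So $\kappa$ is nef.
\end{proof}

\begin{lemma}\label{transition}
No root orthogonal to $f_j$ has period identically $1$ near $\lmd_j$ or $\lmd_{j-1}$. The markings at the $\lmd_j$ all have the same type, and can be labelled so that those at $\lmd_{j-1}$ and $\lmd_j$ differ by $w_j$ along $I_j$.
\end{lemma}

\begin{proof}
For such a root, $\kappa\cdot\delta$ would be constant by \eqref{dk}, hence zero. This contradicts (T1) and Proposition \ref{kappa}. Consequently, for general $\lmd$ near either end of $I_j$, all components of singular fibers of $f_j$ outside $C$ are $(-1)$-curves. A $(-1)$-curve persists outside a discrete set of parameters, so we get the same set of classes at both ends. Those meeting $C_i$, for $i\ne j,j+k$, are exceptional in both markings. The rest form fibers with two components, meeting $C_j$ and $\ol C_j$ respectively. In the half of $S_\lmd$ containing $C_{j+1}$, the marking at $\lmd_{j-1}$ contracts the components meeting $C_j$, and the marking at $\lmd_j$ contracts the others. So the change is $e_a\mapsto f_j-\ol e_a$ for $j(a)=j$, which is $w_j$.

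The pull-back of $H^2(M)$ to $S_\lmd$ has rank $n$ and is anti-invariant under the bar. So it spans the anti-invariant part of $\Lmd$, which therefore has trivial monodromy. As $w_j$ fixes each $e_a-\ol e_a$, the labels return to themselves around the circle.
\end{proof}

A twistor space is \emph{framed} if we have chosen a cyclic pencil, the coordinates $\lmd$ and $z$, and the labels of the $C_i$ and $e_a$, as above.

\subsection{The datum of a twistor space}

Fix a type. Given $\lmd_1,\dots,\lmd_k\in\mathbb{RP}^1$ in cyclic order, take the constant system $\Lmd$ near each $I_j\cup\{\lmd_j\}\cup I_{j+1}$, and glue these by $w_j$ along $I_j$. The result is a local system $\LL$ near $\mathbb{RP}^1$.

\begin{definition}\label{datum}
A \emph{configuration} $\cc$ consists of the $\lmd_j$, a finite set $\Sigma\subset\HH$, and an extension of $\LL$ to $\HH\setminus\Sigma$ with structure group $W$. We require that the monodromy around $\zeta\in\Sigma$ be a product of $\mu_\zeta\ge1$ reflections generating a finite group, and that $\sum\mu_\zeta=N$. It is \emph{simple} if all $\mu_\zeta=1$.

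A \emph{period function} for $\cc$ is a holomorphic section $\theta$ of $\LL^+_\CC$, bounded near $\Sigma$, such that $\kappa=\im\theta$ is bounded and has boundary value $f_j$ on $I_j$. It is \emph{positive} if $\kappa$ takes values in $\PP$.

A \emph{datum} is a triple $(\cc,\theta,\psi)$, with $\theta$ positive and $\psi\in\Hom(\Lmd/\Lmd^+,U(1))$, such that $\vp(x):=\psi(x)\exp(\pi\,\theta\cdot x)$ satisfies
\begin{equation}\label{distinct}
\vp(e_a-e_b)\not\equiv1\qquad\text{whenever } a\ne b,\ j(a)=j(b).
\end{equation}
\end{definition}

By Schwarz reflection, $\theta-\frac1\pi\log(\lmd-\lmd_j)(f_j-f_{j+1})$ is holomorphic at $\lmd_j$, and $\vp$ extends to the lower half-plane with $\vp_{\bar\lmd}(\ol x)=\ol{\vp_\lmd(x)}$. We put $\kappa_{\bar\lmd}=\kappa_\lmd$. By (H), the limit $\theta(\zeta)$, being fixed by the monodromy at $\zeta$, is orthogonal to the roots of the $\mu_\zeta$ reflections.

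Analytic continuation to $\lmd_j$ and Lemma \ref{roots} (ii) show that for a datum
\begin{equation}\label{nonull}
\text{no root has $\vp(\delta)\equiv1$ and $\kappa\cdot\delta\equiv0$ on an open set.}
\end{equation}
In particular $\theta$ lies in no mirror of $W$, so its general value has trivial stabilizer. Hence the $\lmd_j$ and a germ of $\theta$ at the boundary determine $\cc$.

\begin{proposition}\label{necessary}
The periods of the members of a framed twistor space are given by a datum, with $\kappa$ as in Proposition \ref{kappa} and with $\Sigma$ the set of singular members over $\HH$.
\end{proposition}

\begin{proof}
The Euler numbers of $Z\setminus C$ and of each $S_\lmd\setminus C$ with $\lmd$ real are all $2N$. So the Milnor numbers of the non-real members add up to $2N$, and those over $\HH$ add up to $N$. As $Z$ is smooth, the monodromy at a singular member is a product of that many reflections in vanishing cycles, which generate the Weyl group of the singularities. Vanishing cycles are roots orthogonal to $H^2(M)$, so they lie in $\Lmd^+$. By Lemmas \ref{roots} (i) and \ref{transition} we obtain a configuration.

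Put $\theta\cdot x=\frac1\pi\log|\vp(x)|+i\kappa\cdot x$. This is holomorphic by \eqref{dk}. It is invariant under the involution of $\Lmd$ on $I_j$, hence everywhere. The unitary character $\psi=\vp e^{-\pi\theta}$ is locally constant. On $I_j$ the periods of $x+\ol x$ and $f_j$ are positive, and $\kappa$ is even on these classes. So $\psi$ is trivial on $\Lmd^+$. Condition \eqref{distinct} is in Lemma \ref{transition}. Positivity follows from Proposition \ref{kappa} and Lemma \ref{cone} below.
\end{proof}

We say that this datum is \emph{realized} by the twistor space.

\section{The boundary value problem}\label{s:linear}

Call $\cc$ \emph{non-degenerate} if zero is the only bounded harmonic section of $\LL^+_\RR$ vanishing on the arcs $I_j$. We write $\cc_\nu\to\cc$ if $\lmd_j^\nu\to\lmd_j$ and, for arbitrarily small discs around $\Sigma$ and large $\nu$, the following holds. Outside the discs the local systems agree. On the disc around $\zeta$ the monodromy lies in a fixed finite group as in Definition \ref{datum}. Splitting each $\zeta$ into $\mu_\zeta$ points shows that every configuration is a limit of simple ones. By (H), the simple configurations form a connected manifold.

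\begin{lemma}\label{solve}
A non-degenerate $\cc$ has a period function, unique up to adding a $W$-invariant vector of $\Lmd^+_\RR$. If $\cc_\nu\to\cc$, then $\cc_\nu$ is non-degenerate for large $\nu$, and for a suitable choice of these vectors $\theta_\nu\to\theta$.
\end{lemma}

The convergence is locally uniform on $\ol\HH\setminus\Sigma$, after subtraction of the logarithmic terms. Near $\zeta\in\Sigma$ it means that the values of $\theta_\nu$ stay close to $\theta(\zeta)$.

\begin{proof}
Choose a Euclidean metric on $\LL^+_\RR$ which is flat near $\Sigma$. On sections of class $W_0^{1,2}$ the Dirichlet problem is a compact perturbation of a coercive one, so it has index zero. Its solutions are bounded, as one sees on local branched covers. After subtracting near each $\lmd_j$ the explicit solution
\[
\vartheta f_j+(1-\vartheta)f_{j+1},\qquad \vartheta=\tfrac1\pi\arg(\lmd-\lmd_j),
\]
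we obtain a unique $\kappa$. A harmonic conjugate of $\kappa$ has affine monodromy, with a fixed point at each $\zeta$. To make it a section we must prescribe the products of the constant of integration with the $N$ roots. This is possible, uniquely up to invariants, since the roots are independent.

Inside the small discs the norm of a harmonic section is subharmonic, for an invariant metric. Outside them we have normal families and reflection. Suppose that the $\cc_\nu$ were degenerate, or that $\sup|\kappa_\nu|\to\infty$. Dividing by the supremum would give in the limit a non-zero homogeneous solution for $\cc$. Hence $\kappa_\nu\to\kappa$. The linear equations for the constants of integration converge as well, and the maximum principle gives the assertion near $\Sigma$.
\end{proof}

\begin{lemma}\label{cone}
Let $\kappa$ be a bounded harmonic section with boundary values $f_j$ and with values in $\ol\PP$. Then it has values in $\PP$, also at $\Sigma$, and $\partial_y(\kappa\cdot f_j)>0$ on $I_j$, where $y=\im\lmd$. Near each boundary point, $\kappa$ lies in the convex cone spanned by $f_j$, $f_{j+1}$ and a compact subset of $\PP$. All this persists for nearby solutions. In particular, positivity is an open and closed condition.
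\end{lemma}

\begin{proof}
If $\kappa$ reaches $\partial\PP$, then $\kappa\cdot x$ has an interior zero for some non-zero $x\in\ol\PP$. It then vanishes identically, along with its continuations. So some non-zero vector of $\ol\PP$ is orthogonal to both $f_j$ and $f_{j+1}$, which is absurd. The inequality on $I_j$ is Hopf's lemma.

Near a point of $I_j$, write $\kappa=f_j+yb$ with $b$ smooth and $b\cdot f_j>0$. Then
\[
\kappa=(1-Ay)f_j+y(Af_j+b),
\]
and $Af_j+b\in\PP$ for a large constant $A$. Near $\lmd_j$, reflection gives in the same way
\[
\kappa=(\vartheta-Ay)f_j+(1-\vartheta-Ay)f_{j+1}+y\big(A(f_j+f_{j+1})+b\big).
\]
The first two coefficients are non-negative near $\lmd_j$, because $\min(\vartheta,1-\vartheta)\ge y/(\pi|\lmd-\lmd_j|)$. These expressions are stable under small changes of $b$ and $\lmd_j$.
\end{proof}

\begin{proposition}\label{connected}
A configuration with a positive period function is non-degenerate. Any two such simple configurations are joined by a path of non-degenerate simple configurations.
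\end{proposition}

\begin{proof}
Let $v$ be a homogeneous solution. By Lemma \ref{cone}, the set of $s\in\RR$ for which $\kappa+sv$ has values in $\PP$ is open and closed. As $\PP$ contains no line, $v=0$. The same argument proves non-degeneracy on every smooth Jordan domain $D\Subset\HH$ containing $\Sigma$; it is simpler, since $\kappa\in\PP$ on $\partial D$.

Join the two configurations by any path of simple ones, induced by an isotopy $g_u$, $0\le u\le1$, of $\ol\HH$. Choose an isotopy of $\ol\HH$, fixing $\Sigma$, onto Jordan domains $D_s$ with $D_0=\HH$ and $D_s\Subset\HH$ for $s>0$. Transport the boundary structure along the isotopies and uniformize $g_u(D_s)$. This gives a square of simple configurations, whose sides $u=0$ and $u=1$ are non-degenerate by the first part.

With metrics as in Lemma \ref{solve}, depending continuously on $u$, harmonic sections satisfy $\Delta|v|^2\ge-A|v|^2$. Here $A$ is independent of $u$, and we use the disc model. Choose $D_1$ to be a very thin neighborhood of an arc through $\Sigma$. By the Faber--Krahn inequality, the first Dirichlet eigenvalue of every $g_u(D_1)$ exceeds $A$. So the side $s=1$ is non-degenerate too.
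\end{proof}

\section{Deformations and limits of the twistor spaces}\label{s:limit}

Throughout this section $(\cc,\theta,\psi)$ is a datum, and $(\cc_\nu,\theta_\nu,\psi_\nu)$ are triples converging to it. A root is \emph{null} at $\lmd_*$ if $\vp(\delta)=1$ and $\kappa\cdot\delta=0$ there. At $\lmd_j$ this is to mean that $\vp^0(\delta)=1$ and $\delta\perp f_j,f_{j+1}$. The null roots at a point form a finite root system. The roots of the local monodromy at a point of $\Sigma$ are null.

\subsection{Families of threefolds}

A \emph{model} is a space over $\CP^1$, containing $E$, which is locally pulled back by $\vp$ from families of the following two kinds, chosen symmetrically under conjugation.
\begin{itemize}
\item A universal family as in (T2), where $W_*$ contains the local monodromy of $\cc$ and the $\cc_\nu$.
\item At $\lmd_j$, the family of Lemma \ref{corner}, with parameters $(t,\vp^0)$. We also allow the variant in which the sections meeting at $t=0$ are blown up as a single divisor in $E$. Then $\vp^0$ is taken modulo the group $W_*$ permuting them.
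\end{itemize}
The pieces are glued, over open sets where the fibers are smooth, by the isomorphisms of (T1).

\begin{lemma}\label{family}
After passing to a subsequence, a model is the central fiber of a holomorphic family over a ball, in which a sequence of fibers tending to the center are models for $(\cc_\nu,\theta_\nu,\psi_\nu)$. All these models have real structures, which converge. If $\OO(E)$ has degree $-1$ on the curves $\{c\}\times\CP^1$ in one fiber, then $E$ contracts to $C$ in the whole family. The contracted family is smooth along $C$, and the surfaces become a pencil with base scheme $C$.
\end{lemma}

\begin{proof}
Cover $\CP^1$ by finitely many open sets $D_*$ as in the definition, and let $B_*$ be the bases of the local families. The spaces $D_*\times B_*$, with the positions of the $\lmd_j$ as further complex parameters, glue to a complex manifold along the graph of $\vp$. By universality the local families glue over it. The graphs of the $\vp_\nu$ are compact curves converging to that of $\vp$. So they belong to its Douady space. Resolve this space, pass to a subsequence, and pull the family back. The reality of the periods and the uniqueness in (T1) give the real structures.

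The degree of $\OO(E)$ is constant in the family. By Fujiki \cite[Theorem 2]{F1}, a Cartier divisor can be blown down along a proper map if its conormal bundle is relatively ample and all its positive powers have vanishing first direct image. This applies to $E\to C$, over the ball. Near $\{c\}\times\CP^1$, the bundle $\OO(-E)$ is the pull-back of $\OO(1)$, by the same vanishing. So the ideal of $E$ is generated by two functions $s_0,s_1$ with $s_0/s_1=\lmd$. Since $\OO(-1)$ has no cohomology, each fiber $S_\lmd$ embeds in the blowdown as the Cartier divisor $s_0=\lmd s_1$. For general $\lmd$ this divisor is smooth over the ball at $c$. Hence so is the blowdown.
\end{proof}

\begin{proposition}\label{open}
If $(\cc,\theta,\psi)$ is realized, then so is $(\cc_\nu,\theta_\nu,\psi_\nu)$ for large $\nu$.
\end{proposition}

\begin{proof}
By Proposition \ref{kappa}, all null roots at a non-real point come from the singularities of the member. So $\hat Z$ is a model, by (T2) and Lemma \ref{corner}. Lemma \ref{family} gives, for a subsequence of any subsequence, small deformations of $Z$ with real structure. These are twistor spaces by Kodaira's stability theorem. They have cyclic pencils with periods $\vp_\nu$, and $\vp_\nu$ determines $\kappa_\nu$ by \eqref{dk} and the boundary values.
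\end{proof}

\subsection{The contracted model}

At each $\lmd_*$ we now make a canonical choice. If $\lmd_*\in\HH$, take the marked surface with period $\vp_{\lmd_*}$ on whose internal curves $\kappa_{\lmd_*}$ is non-negative. It exists by (T1), since $\kappa_{\lmd_*}\in\PP$. If $\lmd_*\in I_j$, take the standard surface. In both cases contract the null internal curves. At $\lmd_j$ use the variant described above. Thus $W_*$ is always the Weyl group of the system $\Delta_*$ of null roots.

\begin{lemma}\label{contracted}
These local families glue to a model. If the $(\cc_\nu,\theta_\nu,\psi_\nu)$ are realized by $Z_\nu$, then for large $\nu$ there is a real morphism from $\hat Z_\nu$ to the $\nu$-th model of Lemma \ref{family}, which is an isomorphism over the smooth points of the fibers.
\end{lemma}

\begin{proof}
Let $A$ be a class which is ample on the resolved fibers of the local family near $\lmd_*$ (for $t\ne0$, if $\lmd_*=\lmd_j$). We claim that for $\lmd$ near $\lmd_*$ and $\nu$ large or infinite,
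\begin{equation}\label{claim}
\vp_{\nu,\lmd}(\delta)=1,\quad A\cdot\delta>0\ge\kappa_{\nu,\lmd}\cdot\delta\quad\Longrightarrow\quad\delta\in\Delta_* .
\end{equation}
Mirrors are locally finite in $\PP$. So only finitely many roots satisfy $A\cdot\delta>0\ge x\cdot\delta$ for some $x$ in a given compact subset of $\PP$. The same is true for $x=f_j$. Indeed, the roots orthogonal to $f_j$ lie in a negative definite lattice, since $f_j\cdot C_j=1$. If $f_j\cdot\delta<0$, then $\delta\perp H=A+sf_j$ for some $s>0$. The Cauchy--Schwarz inequality in $H^\perp$ gives $1\le2(f_j\cdot H)^2/H^2$, so $s\le A\cdot f_j$.

By Lemma \ref{cone}, therefore, only finitely many roots occur in \eqref{claim}. After shrinking the neighborhood, each of them satisfies the hypotheses in the limit. It is then a sum of internal curves at $\lmd_*$, so $\kappa_{\lmd_*}\cdot\delta\ge0$ and $\delta$ is null. At $\lmd_j$, Lemma \ref{corner} first forces $\delta\cdot f_j=\delta\cdot f_{j+1}$. This number is the limit of $\kappa\cdot\delta$, and it is non-negative because $f_j$ is nef. So again $\delta$ is null, and \eqref{claim} is proved.

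By \eqref{nonull} and \eqref{claim}, over a punctured neighborhood of $\lmd_*$ the fibers for the limit datum are smooth, and $\kappa$ is positive on their internal curves. So the local families glue by (T1).

On the resolution of a member of $Z_\nu$, the class $\kappa_\nu$ is non-negative on internal curves, and zero on the contracted ones. By \eqref{claim}, this surface and the resolved fiber of the model have systems of positive roots which differ only inside $\Delta_*$. By (T1) they are isomorphic after changing the marking by an element of $W_*$. Contracting the curves in $\Delta_*$ gives the required morphism on each fiber. It is holomorphic in $\lmd$ by (T2), and by Lemma \ref{corner} at the reducible members.
\end{proof}

\subsection{Limits}

\begin{proposition}\label{closed}
If all $(\cc_\nu,\theta_\nu,\psi_\nu)$ are realized, then so is $(\cc,\theta,\psi)$. Moreover, a datum is realized by at most one framed twistor space.
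\end{proposition}

\begin{proof}
By Lemmas \ref{family} and \ref{contracted}, the contracted models blow down to a convergent sequence $Z'_\nu\to Z'$. The twistor space $Z_\nu$ agrees with $Z_\nu'$ near $C$ and over the smooth points of the members.

\emph{Step 1: the lines through $C$.}
By Lemma \ref{cone} and the logarithmic terms, $\vp_\lmd(f_j)$ increases from $0$ to $\infty$ on $I_j$, with positive derivative. So for a smooth point $c$ of $C$ on $C_j$, there is a unique $\lmd\in I_j$ with $\vp_\lmd(f_j)=|z(c)|^2$. The fiber $L_c\subset S_\lmd$ of $f_j$ through $c$ passes through $\sigma(c)$, so it is real.

If $L_c$ were singular, it would pass through a blown-up point, and $\theta\cdot r_a$ would vanish at $\lmd$ for some $a$ with $j(a)=j$. But $\theta_\nu\cdot r_a$ has no zero in a fixed neighborhood of $\lmd$. A real zero would give a singular real fiber in $Z_\nu$, and a non-real one would give a point of $\Sigma_\nu$ by Proposition \ref{kappa}. By Hurwitz's theorem and \eqref{nonull}, $L_c$ is smooth.

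In the model, $L_c$ has trivial normal bundle, and its deformations are the fibers of $f_j$ in nearby members. Its normal bundle in $Z'$ is the elementary transform of this at $c$ and $\sigma(c)$, in the directions of the deformations fixing $c$ and fixing $\sigma(c)$. These directions differ since $d\vp(f_j)\neq0$. So the normal bundle is $\OO(1)^{\oplus2}$. For a node $c$ we take for $L_c$ the double line of the reducible member, which has the same normal bundle.

By Kodaira's theorem, the real deformations of $L_c$ foliate a neighborhood of it in $Z'$ and in $Z_\nu$, and these foliations converge. One leaf in $Z_\nu$ is the twistor line through $c$. The set of leaves which are twistor lines is open and closed, so all of them are. Thus the twistor fibrations converge smoothly on a neighborhood $\mathcal U$ of the union of the $L_c$.

\emph{Step 2: estimates.}
Choose $\lmd_0\in I_1$ with no null root. The members $S_\nu$ over $\lmd_0$ converge smoothly to a smooth surface $S\subset Z'$. Let $X$ be one of the two halves into which the real fibers of $f_1$ divide $S$, and identify the corresponding halves of the $S_\nu$ with $X$. The twistor fibration of $Z_\nu$ identifies $X$ with the complement of a circle in $M$. By \cite{Pon}, the conformal class contains a scalar-flat K\"ahler metric $\omega_\nu$ on $X$. By Step 1 the conformal classes converge on a connected open set $U$, which contains $C\cap X$ and a collar of $\partial X$. The equation $d\omega_\nu=0$ determines the conformal factor up to a constant. So after scaling, $\omega_\nu$ converges smoothly on $U$. Choose a compact domain $K\subset X\setminus C$ with $X\setminus U$ in its interior.

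The union of $C$ and one real fiber is connected and supports a divisor of positive square. By the choice of $\lmd_0$ it meets every curve in $S$. So it supports an ample divisor, and there is a strictly plurisubharmonic function $\rho$ near $K$. It remains so on $S_\nu$, and defines K\"ahler metrics $g_\nu$ which converge.

Drop the index, and put $h=\log(\omega^2/\Omega\wedge\ol\Omega)$. Then $\Ric=-i\partial\bar\partial h$, and $h$ is harmonic since $\omega$ is scalar-flat. Bochner's formula gives the following case of an identity of Chen--Cheng \cite{CC}:
\[
\Delta\big(e^{h/2}|\partial h|^2\big)=e^{h/2}\Big(\big|\nabla_i\nabla_lh+\tfrac12h_ih_l\big|^2+|\Ric|^2\Big).
\]
By the maximum principle, $h$ and $|\partial h|_\omega$ are uniformly bounded on $K$, since they are so on $\partial K\subset U$. The Chern--Lu inequality reads $\Delta\log\tr_\omega g\ge-|\Ric|-A\tr_\omega g$, with $A$ uniform. Hence
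\[
\Delta\Big(\log\tr_\omega g+(A+1)\rho+e^{h/2}|\partial h|^2\Big)\ge\tr_\omega g-|\Ric|+e^{h/2}|\Ric|^2\ge\tr_\omega g-A'.
\]
So $\tr_\omega g$ is uniformly bounded. With the bound on $h$, this shows that $\omega_\nu$ is uniformly equivalent to $g_\nu$, and that $h$ is uniformly Lipschitz. Local potentials thus have bounded Laplacian and solve Monge--Amp\`ere equations with uniformly positive Lipschitz right-hand sides. By \cite[Theorem 1.1]{Wa} they are bounded in $C^{2,\alpha}$. Schauder estimates for $\Delta h=0$ and for the Monge--Amp\`ere equation now give bounds on all derivatives.

\emph{Step 3: the limit.}
A subsequence of the conformal structures converges smoothly on $X$, and near the circle by Step 1. So it converges on $M$, and the $Z_\nu$ converge to a twistor space $Z$ containing a copy of $\mathcal U$. Take the pairs of sections of $F$ with ratio $\lmd$, normalized in the supremum norm. A subsequence converges, and defines on $Z$ the extension of the pencil on $\mathcal U$. Its member over $\lmd_0$ is $S$. The base curve is anticanonical on $S$, hence connected, and it equals $C$ inside $\mathcal U$. So the pencil is cyclic. The $\lmd_j$ are read off in $\mathcal U$. The marking on $I_1$ is read off from the singular fibers on $S$, as in Lemma \ref{transition}. The periods near $\lmd_0$ are the limits of the $\vp_\nu$. As the germ of $\theta$ determines $\cc$, the datum of $Z$ is $(\cc,\theta,\psi)$.

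\emph{Step 4: uniqueness.}
Two realizations have the same contracted model, so they are isomorphic near $S$. The induced map on $X$ and the induced map on twistor lines near the circle define a real-analytic diffeomorphism of the 4-manifolds. It is conformal near the circle, hence everywhere. It lifts to an isomorphism of the framed twistor spaces.
\end{proof}

\section{Defining equations}\label{s:eq}

\subsection{The general case}

\begin{theorem}\label{main}
Fix a type. Taking periods is a bijection from the isomorphism classes of framed twistor spaces of this type onto the set of all data $(\cc,\theta,\psi)$ in the sense of Definition \ref{datum}. The general member $S_\lmd$ is the toric surface blown up at the points
\[
z=\psi(e_a)\exp(\pi\,\theta(\lmd)\cdot e_a)\ \text{ on } C_{j(a)},\qquad
z=\ol{\psi(e_a)}\exp(\pi\,\theta(\lmd)\cdot e_a)\ \text{ on }\ol C_{j(a)},
\]
where its boundary is identified with $C$ so that the toric classes have period $\psi e^{\pi\theta}$.
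\end{theorem}

\begin{proof}
By Propositions \ref{necessary} and \ref{closed} and by (T1), it remains to show that every datum is realized.

We first find one twistor space of the given type. Specialize the points on each $C_j$ and $\ol C_j$ to infinitely near points at one end of that curve. The standard surface specializes to a toric surface $S_0$ with symmetric fan. By \cite{J,F2}, $S_0$ is a real member of a cyclic pencil on a Joyce twistor space $Z_0$, and we may choose the member whose twistor lines have class $f_1$. As $Z_0$ is Moishezon, $H^2(\Theta_{Z_0}(-S_0))=0$ \cite[Lemma 1.9]{C}. So, as in \cite{H4} and \cite[\S5.3]{H2}, every small real deformation of $S_0$ lies in a twistor space $Z$. Take a standard surface with distinct points. Since $H^1(\OO_Z)=0$, its cycle $C$ is the base curve of a real pencil. The singular fibers of $f_1$ show that the type is the given one. By Propositions \ref{connected} and \ref{open} and Lemma \ref{solve}, some datum with simple configuration is then realized.

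For a simple configuration, \eqref{distinct} is automatic. Otherwise $\theta\cdot(r_a-r_b)\equiv0$. The monodromy group is $W$, so applying $s_a$ gives $\theta\cdot r_a\equiv0$. This contradicts $f_{j(a)+1}\cdot r_a=1$.

By Lemma \ref{solve}, the triples $(\cc,\theta,\psi)$ with $\cc$ simple and non-degenerate form a bundle with connected fibers over the space of such $\cc$. The realized triples form an open subset by Proposition \ref{open}. It is closed by Lemma \ref{cone} and Proposition \ref{closed}. By Proposition \ref{connected} it contains every positive simple triple. Finally, any datum is a limit of simple triples, which are positive by Lemma \ref{cone}. So it is realized, by Proposition \ref{closed}.
\end{proof}

\begin{corollary}\label{finite}
If $W$ is finite, then every configuration has a period function, which is positive. So it is realized together with every $\psi$ satisfying \eqref{distinct}. Every Moishezon twistor space on $n\CP^2$ with $n\ge4$ and $\dim|F|=1$ arises in this way.
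\end{corollary}

\begin{proof}
There is a $W$-invariant Euclidean metric, so every configuration is non-degenerate by the maximum principle. Positivity is open and closed, and the simple configurations are connected and dense.

When $\dim|F|=1$, the base curve is elliptic or a cycle of $2k\ge2$ curves on which $\sigma$ acts as above \cite{Kr}, \cite[Proposition 3.1]{HK}. If $Z$ is Moishezon, then $-K_S$ is big on a general real member. So $C$ supports a divisor of positive square, by Zariski decomposition. As $C^2=8-2n\le0$, this excludes the elliptic case and $k=1$. By the Hodge index theorem the $r_a$ span a negative definite lattice, so $W$ is finite.
\end{proof}

\begin{remark}\label{fail}
The last argument shows that the twistor spaces with infinite $W$ are not Moishezon. For them positivity can be a real restriction. Let $N=2$ and $r_1\cdot r_2\ge3$. Then $s_1s_2$ has an eigenvector $x\in\ol\PP$ with eigenvalue greater than $1$. If $\theta$ is positive, the positive harmonic function $\kappa\cdot x$ is multiplied by this eigenvalue, or its inverse, on going around both points of $\Sigma$. By Harnack's inequality the two points cannot be too close in the hyperbolic metric.
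\end{remark}

\subsection{The quartic hypersurface}

Let $n\ge4$ and $m=n-2$. The twistor spaces of \cite{H2} are those containing a real member whose cycle has $k=n-1$ and self-intersection numbers $1-n,-2,\dots,-2,-1$, obtained as in \cite[\S2.1]{H2}. Their type is
\[
v_1=(1,0),\quad v_i=(2-i,1)\ \ (2\le i\le k),\qquad j(1)=j(2)=1,\quad j(3)=2 .
\]
Indeed, a symmetric fan with $k\ge3$ has only negative self-intersection numbers. So no $e_a$ meets $C_k$. We contract $C_k,\dots,C_3$ and their conjugates in turn, and read off the type on $\CP^1\times\CP^1$.

By \cite[\S2]{H2}, $h^0(mF)=n+1$, and $|mF|$ gives a double covering of the scroll
\[
(z_0:\dots:z_n)=(1:\lmd:\dots:\lmd^m:X:Y),
\]
branched along a quartic section. On a smooth member it is the anticanonical map of the surface obtained by the contractions just mentioned.

Choose parameters
\[
\lmd_1<\dots<\lmd_m,\qquad d_1<d_2<d_3,\qquad c_1,c_2,c_3>0,\qquad|\tau|=1,
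\]
and put
\[
P(\lmd)=\prod_{j=1}^m(\lmd-\lmd_j),\qquad B(w)=w-\sum_{i=1}^3\frac{c_i}{w-d_i}.
\]
The function $P(B(w))$ has $4m$ real zeros. Let $\xi_1,\dots,\xi_{2m}$ be those less than $d_2$, and put
\begin{equation}\label{g}
g(w)=c\,\frac{(w-\xi_1)\cdots(w-\xi_{2m})}{(w-d_1)^{m-1}(w-d_2)^m(w-d_3)} .
\end{equation}
Let $g_1,\dots,g_4$ be the values of $g$ at the solutions of $B(w)=\lmd$, and fix $c>0$ by $g_1g_2g_3g_4=P^2$. Then
\[
A_1=\sum g_i,\qquad A_2=\sum_{i<l}g_ig_l,\qquad A_3=\sum P/g_i
\]
are real polynomials in $\lmd$, of degrees at most $m$, $2m$ and $m$.

\begin{theorem}\label{quartic}
Up to coordinates on the scroll, the branch divisors of the twistor spaces of \cite{H2} are exactly the quartics
\begin{equation}\label{final}
4P\,(\tau X+\tau^{-1}Y+A_1)(\tau^{-1}X+\tau Y+A_3)=\big(XY+(\tau^2+\tau^{-2})P-A_2\big)^2,
\end{equation}
where the parameters take all values except those satisfying simultaneously
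\begin{equation}\label{bad}
c_2=(d_2-d_1)(d_3-d_2),\qquad c_1(d_3-d_2)=c_3(d_2-d_1),\qquad\tau^2=(-1)^{n-1}.
\end{equation}
\end{theorem}

In homogeneous coordinates $P$ becomes $z_0f(z_0,\dots,z_{n-2})$. So for $\tau^4\ne1$, taking the two other linear factors as coordinates gives \eqref{honda}, with $Q$ completely determined.

\begin{proof}
\emph{The data.}
Here $W$ is the symmetric group on four letters. Write $r_1=\epsilon_1-\epsilon_2$, $r_3=\epsilon_2-\epsilon_3$ and $r_2=\epsilon_3-\epsilon_4$, with $\sum\epsilon_i=0$, and put $t_i=\pi\theta\cdot\epsilon_i$. Then $w_1=(12)(34)$, $w_2=(23)$, and the other $w_j$ are trivial. A configuration amounts to a four-sheeted covering of $\HH$ with total ramification three and connected boundary, with a labelled sheet. The covering surface is a disc. Put $\lmd_k=\infty$. Then the covering is uniquely of the form $\lmd=B(w)$, where $w=\infty$ lies on the sheet labelled $1$ in the marking at $\lmd_k$.

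The $t_i$ are the branches of one function $t(w)$. On $I_1$ we have $\im(t_1,\dots,t_4)=\frac\pi2(1,1,-1,-1)$, and on $I_j$, $j\ge2$, we have $\frac\pi2(j,j-2,2-j,-j)$. Follow the boundary, applying $w_1$ and $w_2$. On the four intervals into which the $d_i$ divide $\RR$, from left to right, the values of $\im t/\pi$ over $I_j$ are
\[
1-j/2,\qquad -j/2,\qquad j/2-1,\qquad j/2 .
\]
At a jump, the order of $e^t$ is the left value minus the right value. By reflection $\sqrt P\,e^t$ is a rational function of $w$, and these orders show that it is $i^kg(w)$.

Rescaling the coordinates $z$ absorbs the additive constant in $\theta$, and all of $\psi$ except the value $\tau^2:=\psi(e_2-e_1)$. We have $\vp(e_2-e_1)=\tau^2e^{t_1+t_4}$, and $t_1+t_4$ is real on the boundary. So \eqref{distinct} fails exactly when $\tau^2=1$ and $t_1+t_4\equiv0$. By the maximum principle, the latter holds if and only if the monodromy preserves the partition $\{1,4\},\{2,3\}$. This means that $B$ is invariant under a M\"obius involution exchanging $d_2$ with $\infty$ and $d_1$ with $d_3$. Comparing residues gives the first two equations in \eqref{bad}. By Corollary \ref{finite}, all other parameter values are realized.

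\emph{The equation of one member.}
After the contractions, a general member is $\CP^1\times\CP^1$ blown up at six points. They are $y=p_1,p_2$ on $C_1=\{x=0\}$, $y=q_1,q_2$ on $\ol C_1$, $x=p_3$ on $C_2=\{y=0\}$, and $x=q_3$ on $\ol C_2$. The periods are $\vp(r_a)=p_a/q_a$ for $a=1,2$, $\vp(r_3)=q_3/p_3$, and $\vp(e_2-e_1)=p_1/p_2$. After scaling $x$ and $y$ we therefore have
\[
p_1,q_1=\tau e^{\pm(t_1-t_2)/2},\quad p_2,q_2=\tau^{-1}e^{\pm(t_3-t_4)/2},\quad q_3=\frac{p_1p_2}{p_3}=\eta:=e^{(t_1+t_2)/2}.
\]
The anticanonical system is spanned by $1$ and
\[
X_0=\frac{(y-p_1)(y-p_2)}{xy}-\frac y\eta-\frac\eta y,\qquad
Y_0=\frac{x(y-q_1)(y-q_2)}y-\eta y-\frac1{\eta y}.
\]
Eliminating $x$ gives a quadratic equation for $y$, with discriminant
\[
G(\eta,b):=(X_0Y_0+\eta^2+\eta^{-2}-b_2)^2-4(\eta X_0+\eta^{-1}Y_0+b_1)(\eta^{-1}X_0+\eta Y_0+b_3).
\]
Here the $b_i$ are the elementary symmetric functions of $p_1,q_1,p_2,q_2$. Let $a_i$ be those of $e^{t_1},\dots,e^{t_4}$. Put $\gamma_0=\tau^2+\tau^{-2}$ and $\gamma_l=2\cosh(t_1+t_{l+1})$ for $l=1,2,3$. Expanding gives
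\begin{align*}
G={}&X_0^2Y_0^2-4X_0^2-4Y_0^2-2\Big(\sum\gamma_l\Big)X_0Y_0-4(\tau^{-1}a_1+\tau a_3)X_0\\
&-4(\tau a_1+\tau^{-1}a_3)Y_0+\sum\gamma_l^2-2\sum_{l<l'}\gamma_l\gamma_{l'}-16 .
\end{align*}
This is also the expansion of $G(\tau,a)$. (The equality reflects the classical $W(D_4)$-symmetry of affine cubic surfaces.)

\emph{The equation on the scroll.}
The plane quartics have two nodes at the same two conjugate points of the line common to all planes. Make these coordinate points, and translate $X$ and $Y$ by polynomials of degree at most $m$. The branch equation then has leading term $X^2Y^2$ and no other term of degree three or four in $X,Y$. So it equals $\rho_1^2\rho_2^2G$, with $X=\rho_1X_0$ and $Y=\rho_2Y_0$. The coefficients of $Y^2$ and $X^2$ show that $\rho_1^2$ and $\rho_2^2$ are conjugate sections of $\OO(2m)$.

Near each $\lmd_j$, the functions $\gamma_0$ and $\gamma_3$ are bounded. The coefficients of $XY$ and $1$ then show that $\rho_1\rho_2\gamma_1$ and $\rho_1\rho_2\gamma_2$ are bounded too. One of $\gamma_1,\gamma_2$ has a pole of order $1$ at $\lmd_j$ for $j\le m$, and one has a pole of order $m-1$ at $\infty$. Hence $\rho_1^2/P$ is a polynomial of degree at most one.

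If $\tau^4\ne1$, then $\tau^{-1}a_1+\tau a_3\not\equiv0$, because $a_1/a_3$ is real on the boundary. The coefficient of $X$ now shows that $\rho_1/\sqrt P$ is rational, so it is constant. The case $\tau^4=1$ follows by continuity, using the family in Proposition \ref{open} and the constancy of $h^0(mF)$. So we may take $\rho_1=\rho_2=\sqrt P$.

We obtain \eqref{final} with $i^kg$ in place of $g$. That equation is unchanged by $(g,\tau,Y)\mapsto(ig,i\tau,-Y)$. Removing the factor $i^k$ in this way changes the excluded value $\tau^2=1$ into $\tau^2=(-1)^k$, as in \eqref{bad}.
\end{proof}

\subsection{The moduli space}

The real affine group acts freely on the $m+6$ parameters $\lmd_j,c_i,d_i$, with quotient $\RR^{n+2}$. By Theorem \ref{main}, the twistor spaces of \cite{H2}, with the $C_i$ and $e_a$ labelled, are therefore parametrized bijectively by
\[
(\RR^{n+2}\times S^1)\setminus\{\text{the locus \eqref{bad}}\},
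\]
where $\tau^2$ is the coordinate on $S^1$. The moduli space is the quotient by the finite group of changes of labels. In particular it is connected, and we recover the dimension $n+3$ found in \cite[\S5.3]{H2}.

For an arbitrary type, the simple configurations depend on $k+2N$ parameters, the constant in $\theta$ on $k$, and $\psi$ on $n$. The coordinates $\lmd$ and $z$ account for $3+2k$ of these. So when the general framed space has no infinitesimal symmetry preserving the pencil, the moduli space of twistor spaces with a cyclic pencil of that type has dimension $3n-2k+1$.

\end{document}
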